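\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\wcM}{\widetilde{\mathcal{M}}}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
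\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Act}{Act}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ob}{ob}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title{G-kernels on the Free Group Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify $\Gamma$-kernels on the free group factor $M=L(\bF_\infty)$ up to homotopy, for every countable group $\Gamma$. The classifying space of $\Out(M)$ is a $K(\Z,4)$. We prove that the natural map from $\Hom(\Gamma,\Out(M))$ to the space of based maps between the classifying spaces is a weak equivalence onto the components that vanish in real cohomology. Two kernels with the same lifting obstruction are homotopic through kernels with that obstruction. This is a homotopy version of the Connes--Jones--Ocneanu theorem that needs no amenability. We also show that the outer spherical actions of any unitary tensor category with countably many simple objects on the stabilisation of $M$ form a contractible space. This supplies a uniqueness statement for the universality theorem of Popa and Shlyakhtenko.
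\end{abstract}

\maketitle

\section*{Introduction}
Let $\Gamma$ be a countable group and $A$ a factor or a simple unital $C^*$-algebra. A $\Gamma$-kernel on $A$ is a symmetry that is only defined modulo inner automorphisms, that is, a homomorphism
\[
    \bar\alpha\colon\Gamma\to\Out(A)\ .
\]
Choosing representatives $\alpha_g\in\Aut(A)$, and unitaries $u_{g,h}$ that compare $\alpha_g\alpha_h$ with $\alpha_{gh}$, one arrives at a class $\ob(\bar\alpha)\in H^3(\Gamma,\bT)$. This lifting obstruction is zero exactly when $\bar\alpha$ comes from a cocycle action. The basic problem of the subject is to decide how much of $\bar\alpha$ is recorded by invariants of this kind.

On the hyperfinite II$_1$ factor $\cR$, and for amenable $\Gamma$, the obstruction determines an injective kernel up to conjugacy. This is the theorem of Connes \cite{Co75,Co77}, Jones \cite{Jo80} and Ocneanu \cite{Oc85}, and Popa proved its counterpart for subfactors \cite{Po94}. Amenability is essential here. Every non-amenable group has outer actions on $\cR$ that are not outer conjugate \cite{Jo83}. Connes and Jones found cocycle actions of property (T) groups on the free group factor $L(\bF_\infty)$ that cannot be perturbed to actions \cite{CJ85}, and many further examples appear in \cite{Po21}. What does survive without amenability is existence. By Popa and Shlyakhtenko every standard invariant is realised in $L(\bF_\infty)$ \cite{PS03}, and so is every countably generated unitary tensor category \cite{BHP12}.

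For $C^*$-algebras the expected invariants are homotopy classes of maps out of $B\Gamma$. The conjecture of Izumi and Matui to this effect \cite{IM21}, for actions of torsion-free amenable groups on Kirchberg algebras, follows from work of Meyer \cite{Me21} and of Gabe and Szab\'o \cite{GS24}. Izumi carried these ideas over to kernels \cite{Iz23}. Gir\'on Pacheco, Izumi and Pennig \cite{GIP25} then described cocycle actions and kernels as cocycles for the crossed modules $\cG_A=(U(A)\to\Aut(A))$ and $P\cG_A=(PU(A)\to\Aut(A))$, and constructed a natural transformation
\begin{equation}\label{eqn:intromap}
    H^1(\Gamma,\cG)\to[B\Gamma,B^D\cG]\ .
\end{equation}
They showed that it classifies outer cocycle actions on strongly self-absorbing Kirchberg algebras when $\Gamma$ is amenable and $B\Gamma$ is a finite complex. Pennig and Tridimas have since proved that the targets are cohomology groups for strongly self-absorbing $A$ \cite{PT26}. Recent classification theorems concern amenable actions on stably finite algebras \cite{Ga26} and Rokhlin kernels of finite groups \cite{GPS26}.

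This paper asks what \eqref{eqn:intromap} can see when $\Gamma$ is arbitrary. The invariant does not change along a continuous path of kernels, so the most it can do is to classify kernels up to homotopy. We prove that it does so, for all countable groups, on the factor $M=L(\bF_\infty)$. This algebra is a natural place for the question: $\Out(M)$ is a Polish group, so the kernels form a Polish space $\Hom(\Gamma,\Out(M))$, and
\[
    B^DP\cG_M\simeq\cB\Out(M)\simeq K(\Z,4)\ .
\]

Our first main result, Theorem \ref{thm:main}, determines the whole homotopy type of the space of kernels. For every countable group $\Gamma$ the map
\[
    \Hom(\Gamma,\Out(M))\to\Map_*(B\Gamma,\cB\Out(M))\quad,\quad\bar\alpha\mapsto B\bar\alpha
\]
is a weak equivalence onto the union of those components whose class in $H^4(\Gamma,\Z)$ vanishes in $H^4(\Gamma,\R)$. The class of $B\bar\alpha$ is the Bockstein of $\ob(\bar\alpha)$. Behind this lies Theorem \ref{thm:contraction}, by which the liftings $(\alpha,u)$ with a prescribed $3$-cocycle form a contractible space, continuously in the cocycle. In particular, two kernels with the same obstruction are the ends of a path whose interior lies in a single conjugacy class. Even the Connes--Jones cocycle actions can be deformed into the trivial action.

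Our second main result, Theorem \ref{thm:categories}, replaces the group by a unitary tensor category $\cC$ with countably many simple objects. The space of outer spherical actions of $\cC$ on $M\vt B(\ell^2)$ is contractible. Thus the realisations given by \cite{PS03,BHP12} are unique up to homotopy in the strongest sense. It follows that two irreducible finite index subfactors of $M\vt B(\ell^2)$ with the same standard invariant can be deformed into each other (Corollary \ref{cor:subfactors}).

The proofs rest on an explicit \emph{free joining} of two symmetries with the same associator. It lives on a free product, extends both symmetries, and depends continuously on them. We bring it back to $M$ along a path of isomorphisms. This last device is the one Dadarlat and Pennig used to contract the automorphism group of a strongly self-absorbing $C^*$-algebra \cite{DP16}. Ozawa has used it for von Neumann algebras \cite{Oz24}, and we do not claim the contractibility of $\Aut(M)$ itself as new. The joining is related to Popa's observation that a cocycle action untwists after taking a free product with $L(\bF_\infty)$ \cite{Po21}, and to the constructions of \cite{PS03}. The realisation of $3$-cocycles goes back to Eilenberg and MacLane \cite{EM47}, and to Sutherland for factors \cite{Su80}.

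These results do not classify kernels up to conjugacy. On $M$ no classification by the obstruction is possible, even for $\Gamma=\Z$ (Remark \ref{rem:conjugacy}). The joining is never hyperfinite, and we do not settle the corresponding questions for non-amenable groups on $\cR$ or on strongly self-absorbing $C^*$-algebras.

Section \ref{sec:prelim} collects what we need about $L(\bF_\infty)$, kernels and simplicial spaces. In Section \ref{sec:joining} we construct the free joining and the resulting contraction. Section \ref{sec:classifying} compares the space of kernels with the mapping space. Section \ref{sec:categories} treats tensor categories and subfactors. Appendix \ref{appendix} contains the proof of a lifting lemma for $\Out(M)$.

\section{Preliminaries}\label{sec:prelim}
From now on $\Gamma$ is a countable discrete group with unit $e$, and $M=L(\bF_\infty)$ with trace $\tau$. The unitary group of a II$_1$ factor carries the $\|\cdot\|_2$-topology, and its automorphism group carries the topology of pointwise $\|\cdot\|_2$-convergence. Free products are taken with respect to traces. All cochains are normalised, and groups of cochains have the topology of pointwise convergence.

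\subsection{The free group factor}
We use the following facts, for which we refer to \cite{VDN92}.
\begin{enumerate}[(F1)]
\item Voiculescu's functor assigns to a real Hilbert space $H$ the tracial von Neumann algebra $\Phi(H)\cong L(\bF_{\dim H})$ generated by semicircular elements $s(\xi)$. These depend linearly on $\xi\in H$ and have norm $2\|\xi\|$. An isometry $V$ induces a trace-preserving embedding $\Phi(V)\colon s(\xi)\mapsto s(V\xi)$, and $\Phi(H\oplus K)=\Phi(H)*\Phi(K)$.
\item Let $(c_i)$ be a free family of Haar unitaries, or of circular elements, that is free from a subalgebra $P$. If $a_i,b_i\in U(P)$, then $(a_ic_ib_i)$ has the same distribution as $(c_i)$ and is again free from $P$.
\item The $P$-bimodule $L^2(P*Q)\ominus L^2(P)$ is a multiple of the coarse bimodule $L^2(P)\otimes L^2(P)$.
\end{enumerate}

\begin{lemma}\label{lem:intertwiner}
Let $Q$ be a tracial von Neumann algebra and let $\cP\subset\widetilde\cP$ be the inclusion $M\subset M*Q$, or its tensor product with $B(\ell^2)$. Let $\rho,\rho'$ be unital normal endomorphisms of $\cP$, each of which multiplies the trace by a finite constant. If $T\in\widetilde\cP$ satisfies $T\rho(x)=\rho'(x)T$ for all $x\in\cP$, then $T\in\cP$.
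\end{lemma}
\begin{proof}
Subtracting the conditional expectation of $T$ onto $\cP$, we may assume that this expectation is zero. For a non-zero finite projection $f\in\cP$ the vector $\xi=T\rho(f)$ then lies in $L^2(\widetilde\cP)\ominus L^2(\cP)$. Choose unitaries $x_n\in f\cP f$ that tend to zero weakly. We have $\rho'(x_n)\xi\rho(x_n)^*=\xi$, while these vectors tend to zero weakly by (F3). Hence $T\rho(f)=0$, and letting $f$ increase to $1$ gives $T=0$.
\end{proof}

\begin{lemma}\label{lem:path}
Let $K$ be a separable real Hilbert space, let $\wM=M*M*\Phi(K)$, and let $j_0,j_1\colon M\to\wM$ be the inclusions of the first two free factors. There is a pointwise $\|\cdot\|_2$-continuous path of trace-preserving embeddings $\varphi_t\colon M\to\wM$, $t\in[0,1]$, such that $\varphi_0=j_0$, $\varphi_1=j_1$ and $\varphi_t$ is an isomorphism for $0<t<1$.
\end{lemma}
\begin{proof}
Write $M=\Phi(H)$. By (F1) it is enough to join the first two inclusions $V_0,V_1\colon H\to H\oplus H\oplus K$ by a strongly continuous path of isometries that are onto for $0<t<1$. Identify $V_0$ with the extension by zero $L^2_\R(0,1)\to L^2_\R(0,2)$. For $0<t\leq 1/3$ let $f_t\colon(0,2)\to(0,1)$ be the homeomorphism that is the identity on $(0,1-t]$ and affine on $[1-t,2)$, and put $V_t\xi=(f_t')^{1/2}\,\xi\circ f_t$. This is a strongly continuous path of orthogonal maps. It converges strongly to $V_0$, since $V_t\xi=V_0\xi$ for $\xi$ supported in $(0,1-t)$. Treat $V_1$ on $[2/3,1]$ in the same way. The orthogonal group of $H$ is path connected \cite{Ku65}, so we can join $V_{1/3}$ to $V_{2/3}$ by orthogonal maps.
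\end{proof}

The path will be used through two identities. For $0<t<1$, $x\in M$, $y\in\wM$, $\alpha\in\Aut(M)$ and $\gamma\in\Aut(\wM)$ we have
\begin{equation}\label{eqn:ends}
\begin{aligned}
    \|\varphi_t^{-1}(y)-x\|_2&=\|y-\varphi_t(x)\|_2\ ,\\
    \|\varphi_t^{-1}\gamma\varphi_t(x)-\alpha(x)\|_2&=\|\gamma\varphi_t(x)-\varphi_t\alpha(x)\|_2\ .
\end{aligned}
\end{equation}
The right hand sides are jointly continuous in $(t,y,\gamma)$ up to and including $t=0$ and $t=1$. For example, with $K=0$, the formula $\varphi_t^{-1}(\alpha*\id)\varphi_t$ extends continuously by $\alpha$ at $t=0$ and by $\id$ at $t=1$. Therefore $\Aut(M)$ is contractible.

The factor $M$ is full. By \cite{Co74} this means that $\Inn(M)$ is closed in $\Aut(M)$ and that $\Ad\colon PU(M)\to\Inn(M)$ is a homeomorphism. So $\Out(M)$ is a Polish group in the quotient topology. The next lemma is derived from results of Popa--Takesaki and Michael in Appendix \ref{appendix}.

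\begin{lemma}\label{lem:lifting}
The group $U(M)$ is contractible. Every continuous map from a simplex to $\Out(M)$ lifts continuously to $\Aut(M)$, and every continuous map from a simplex to $\Inn(M)$ lifts continuously to $U(M)$.
\end{lemma}

\subsection{$G$-kernels}
We give the set $\Hom(\Gamma,\Out(M))$ of $\Gamma$-kernels the topology of pointwise convergence.

\begin{definition}\label{def:anomalous}
An \emph{anomalous action} of $\Gamma$ on a II$_1$ factor $P$ is a pair of maps $\alpha\colon\Gamma\to\Aut(P)$ and $u\colon\Gamma\times\Gamma\to U(P)$ with $\alpha_e=\id$, $u_{g,e}=u_{e,g}=1$ and
\begin{equation}\label{eqn:alpha}
    \alpha_g\alpha_h=\Ad_{u_{g,h}}\alpha_{gh}\ .
\end{equation}
Its \emph{anomaly} is the cocycle $\omega\in Z^3(\Gamma,\bT)$ determined by
\begin{equation}\label{eqn:omega}
    \alpha_g(u_{h,k})\,u_{g,hk}=\omega_{g,h,k}\,u_{g,h}\,u_{gh,k}\ .
\end{equation}
We write $\cA(\Gamma)$ for the space of anomalous actions on $M$, with the topology of pointwise convergence, and $\cA^\omega(\Gamma)$ for the subspace of those with anomaly $\omega$.
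\end{definition}

The anomaly is a continuous map $\cA(\Gamma)\to Z^3(\Gamma,\bT)$, and its fibre $\cA^1(\Gamma)$ is the space of normalised cocycle actions. Every kernel $\bar\alpha$ lifts to an anomalous action, and $\ob(\bar\alpha)=[\omega]$. Multiplying $u$ by a scalar $2$-cochain, we can make $\omega$ any representative of this class.

The \emph{perturbation} of $(\alpha,u)$ by unitaries $(w_g)_{g\in\Gamma}$ with $w_e=1$ is the anomalous action
\begin{equation}\label{eqn:perturb}
    g\mapsto\Ad_{w_g}\alpha_g\quad,\quad(g,h)\mapsto w_g\,\alpha_g(w_h)\,u_{g,h}\,w_{gh}^*\ .
\end{equation}
It has the same anomaly and the same underlying kernel as $(\alpha,u)$.

\subsection{Simplicial spaces and classifying spaces}\label{subsec:simplicial}
Let $S_nT$ be the set of singular $n$-simplices of a space $T$. A simplicial space $Y$ gives a bisimplicial set $(n,k)\mapsto S_nY_k$. We write $|Y|$ for the geometric realisation of its diagonal, and use the same notation for any bisimplicial set. The space $|Y|$ is naturally weakly equivalent to the fat realisation used in \cite{GIP25}, see \cite{ERW19}. A map of bisimplicial sets that is a weak equivalence on every row, or on every column, induces a weak equivalence of realisations \cite[Chapter IV]{GJ99}.

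For a topological group $G$ with nerve $NG$ we put $\cB G=|NG|$. Thus $B\Gamma=|N\Gamma|$. Evaluating a singular simplex of homomorphisms on a simplex of $N\Gamma$ gives the map
\[
    B\colon\Hom(\Gamma,G)\to\Map_*(B\Gamma,\cB G)\ ,
\]
where, as usual, the source is replaced by the realisation of its singular complex.

For a countable simplicial set $X$ and a simplicial space $Y$, we give the set $\Hom(X,Y)$ of simplicial maps the topology of pointwise convergence. Then $S_n\Hom(X,Y)=\Hom(X,S_nY)$.

\section{The free joining of anomalous actions}\label{sec:joining}
We first realise all anomalies in one continuous family. The formulas are those of \cite{EM47}.

\begin{prop}\label{prop:section}
The anomaly $\cA(\Gamma)\to Z^3(\Gamma,\bT)$ has a continuous section all of whose values have injective underlying kernel.
\end{prop}
\begin{proof}
Let $F$ be the free group on symbols $u_{g,h}$ for $g,h\in\Gamma\setminus\{e\}$ and $x_{h,n}$ for $h\in\Gamma$, $n\in\N$. Put $u_{g,e}=u_{e,g}=1$ and identify $M$ with $L(F)$. Given $\omega$, define endomorphisms $\alpha_g$ of the group $\bT\times F$, fixing $\bT$ pointwise, by
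\[
    \alpha_g(u_{h,k})=\omega_{g,h,k}\,u_{g,h}u_{gh,k}u_{g,hk}^{-1}\quad,\quad\alpha_g(x_{h,n})=u_{g,h}\,x_{gh,n}\,u_{g,h}^{-1}\ .
\]
The first formula remains true when $h=e$ or $k=e$, so \eqref{eqn:omega} holds. This gives \eqref{eqn:alpha} on the generators $x_{k,n}$. On the other generators we compute
\[
    \alpha_g\alpha_h(u_{k,l})=\omega_{h,k,l}\,\omega_{g,h,k}\,\omega_{g,hk,l}\,\omega_{g,h,kl}^{-1}\cdot u_{g,h}\,u_{gh,k}u_{ghk,l}u_{gh,kl}^{-1}\,u_{g,h}^{-1}\ .
\]
The scalar is $\omega_{gh,k,l}$ by the cocycle identity, so \eqref{eqn:alpha} holds on $\bT\times F$. As $\alpha_e=\id$, every $\alpha_g$ is an automorphism of $\bT\times F$. It therefore extends to an automorphism of $L(F)$, which depends continuously on $\omega$.

Let $g\neq e$. A unitary implementing $\alpha_g$ would be a non-zero vector in $\ell^2(F)$ invariant under the permutation $f\mapsto x_{g,n}fx_{e,n}^{-1}$. All orbits of this permutation are infinite, so $\alpha_g$ is outer.
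\end{proof}

Now let $(c_g)_{g\neq e}$ be the canonical generators of $L(\bF_{\Gamma\setminus\{e\}})$, put $c_e=1$, and let
\[
    \wM=M*M*L(\bF_{\Gamma\setminus\{e\}})\ .
\]
Write $M_i=j_i(M)$ for the two copies of $M$. In the next lemma we regard $(\alpha,u)$ as acting on $M_0$ and $(\beta,v)$ as acting on $M_1$.

\begin{lemma}\label{lem:joining}
Let $(\alpha,u),(\beta,v)\in\cA^\omega(\Gamma)$. There are unique automorphisms $\gamma_g$ of $\wM$ with
\begin{equation}\label{eqn:joining}
    \gamma_g(x)=\alpha_g(x)\ ,\quad\gamma_g(y)=c_g\,\beta_g(y)\,c_g^*\ ,\quad\gamma_g(c_h)=u_{g,h}\,c_{gh}\,v_{g,h}^*\,c_g^*
\end{equation}
for $x\in M_0$, $y\in M_1$ and $h\in\Gamma$. They have the following properties.
\begin{enumerate}[(i)]
\item $(\gamma,u)$ is an anomalous action on $\wM$ with anomaly $\omega$.
\item The perturbation of $(\gamma,u)$ by $(c_g^*)$ has the form $(\gamma',v)$, where $\gamma_g'$ restricts to $\beta_g$ on $M_1$.
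\item $\gamma_g$ is outer for $g\neq e$.
\item $\gamma_g$ depends continuously on $((\alpha,u),(\beta,v))\in\cA(\Gamma)\times_{Z^3(\Gamma,\bT)}\cA(\Gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The last formula in \eqref{eqn:joining} reads $1=1$ for $h=e$, and $\gamma_e=\id$. Fix $g\neq e$ and consider the following automorphisms of $\wM$:
\begin{itemize}
\item $\mu$ fixes $M_0*M_1$ and sends $c_h$ to $u_{g,h}c_hv_{g,h}^*$. It exists by (F2).
\item $\pi$ fixes $M_0*M_1$ and sends $c_h$ to $c_{gh}c_g^*$. It comes from an automorphism of the free group, whose inverse is given by the same formula with $g^{-1}$ in place of $g$.
\item $\kappa$ is $\Ad_{c_g}$ on $M_1*W^*(c_g)$ and the identity on the other free factors.
\end{itemize}
Then $\gamma_g=\kappa\,\pi\,\mu\,(\alpha_g*\beta_g*\id)$ satisfies \eqref{eqn:joining}.

(i) Equation \eqref{eqn:omega} is inherited from $(\alpha,u)$, as is \eqref{eqn:alpha} on $M_0$. For $y\in M_1$ we have
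\[
    \gamma_g\gamma_h(y)=u_{g,h}c_{gh}v_{g,h}^*\,\beta_g\beta_h(y)\,v_{g,h}c_{gh}^*u_{g,h}^*=u_{g,h}\,\gamma_{gh}(y)\,u_{g,h}^*\ .
\]
On the remaining generators the two anomalies cancel:
\begin{align*}
    \gamma_g\gamma_h(c_k)&=\gamma_g\big(u_{h,k}c_{hk}v_{h,k}^*c_h^*\big)\\
    &=\big(\alpha_g(u_{h,k})u_{g,hk}\big)\,c_{ghk}\,\big(\beta_g(v_{h,k})v_{g,hk}\big)^*\,v_{g,h}c_{gh}^*u_{g,h}^*\\
    &=u_{g,h}u_{gh,k}\,c_{ghk}\,v_{gh,k}^*c_{gh}^*u_{g,h}^*
    =u_{g,h}\,\gamma_{gh}(c_k)\,u_{g,h}^*\ .
\end{align*}

(ii) By \eqref{eqn:joining} we have $c_g^*\gamma_g(c_h^*)u_{g,h}c_{gh}=v_{g,h}$, and $\Ad_{c_g^*}\gamma_g=\beta_g$ on $M_1$.

(iii) Suppose that $\gamma_g=\Ad_z$. Lemma \ref{lem:intertwiner}, applied to $M_0$ and to $M_1$, gives $z\in M_0$ and $c_g^*z\in M_1$. Then $c_g\in M_0*M_1$, which forces $g=e$.

(iv) Continuity is clear on the generators, hence on the $*$-algebra they generate. That algebra is $\|\cdot\|_2$-dense and each $\gamma_g$ is a $\|\cdot\|_2$-isometry.
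\end{proof}

We call $(\gamma,u)$ the \emph{free joining} of $(\alpha,u)$ and $(\beta,v)$. Recall that a continuous map $f\colon T\to T'$ is \emph{shrinkable} if it has a continuous section $s$ such that $sf$ is homotopic to $\id_T$ over $T'$. Shrinkable maps are homotopy equivalences with contractible fibres, and they are stable under pullback.

\begin{theorem}\label{thm:contraction}
Let $\Gamma$ be a countable group. There is a continuous map
\[
    h\colon\big(\cA(\Gamma)\times_{Z^3(\Gamma,\bT)}\cA(\Gamma)\big)\times[0,1]\to\cA(\Gamma)
\]
over $Z^3(\Gamma,\bT)$ with $h_0(a,b)=a$ and $h_1(a,b)=b$. For $0<t<1$ the anomalous actions $h_t(a,b)$ have injective underlying kernel and differ from each other by conjugation and perturbation. The anomaly $\cA(\Gamma)\to Z^3(\Gamma,\bT)$ is shrinkable. In particular, every $\cA^\omega(\Gamma)$ is contractible.
\end{theorem}
\begin{proof}
Take $\varphi_t\colon M\to\wM$ from Lemma \ref{lem:path}. Fix continuous paths of unitaries $w_g^t$ from $w_g^0=1$ to $w_g^1=c_g^*$, with $w_e^t=1$. Given $a=(\alpha,u)$ and $b=(\beta,v)$, let $(\gamma^t,u^t)$ be the perturbation of their free joining by $(w_g^t)$. By Lemma \ref{lem:joining} it is continuous in $(a,b,t)$, has the same anomaly as $a$ and $b$, and satisfies
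\begin{equation}\label{eqn:boundary}
    \gamma^0_gj_0=j_0\alpha_g\ ,\quad u^0=j_0(u)\ ,\quad\gamma_g^1j_1=j_1\beta_g\ ,\quad u^1=j_1(v)\ .
\end{equation}
Define $h_0$ and $h_1$ as in the statement, and for $0<t<1$ put
\[
    h_t(a,b)=\big(\varphi_t^{-1}\gamma^t\varphi_t\ ,\ \varphi_t^{-1}(u^t)\big)\ .
\]
This is continuous for $0<t<1$. If $(a_n,b_n,t_n)\to(a,b,0)$ with $0<t_n<1$, then \eqref{eqn:ends} and \eqref{eqn:boundary} show that $h_{t_n}(a_n,b_n)\to a$. The same argument applies at $t=1$, so $h$ is continuous. The assertions about $0<t<1$ follow from the construction and Lemma \ref{lem:joining}(iii). Finally, if $s$ is the section of Proposition \ref{prop:section} and $\omega(a)$ is the anomaly of $a$, then $h_t(a,s(\omega(a)))$ is the homotopy required for shrinkability.
\end{proof}

\begin{corollary}\label{cor:sameob}
Let $\Gamma$ be a countable group and $c\in H^3(\Gamma,\bT)$.
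\begin{enumerate}[(i)]
\item Any two $\Gamma$-kernels on $M$ with obstruction $c$ are joined by a path of kernels with obstruction $c$ whose interior lies in one conjugacy class.
\item Among the kernels with obstruction $c$ there is a dense conjugacy class.
\end{enumerate}
Consequently every continuous, conjugation invariant map from $\Hom(\Gamma,\Out(M))$ to a Hausdorff space is a function of the obstruction.
\end{corollary}
\begin{proof}
Fix a cocycle $\omega$ representing $c$. The space $\cA^\omega(\Gamma)$ maps continuously onto the kernels with obstruction $c$, so (i) follows from Theorem \ref{thm:contraction}. Conjugations and perturbations generate a group of homeomorphisms of the Polish space $\cA^\omega(\Gamma)$. By the theorem any two non-empty open sets meet a common orbit. The saturation of each non-empty open set is therefore dense, and Baire's theorem gives a dense orbit. This proves (ii). The last statement follows from either part.
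\end{proof}

\begin{remark}\label{rem:conjugacy}
Homotopy cannot be replaced by conjugacy. For $\zeta\in\bT$ let $\alpha^\zeta$ multiply one free generator of $M$ by $\zeta$ and fix the others. By Lemma \ref{lem:intertwiner} it is outer for $\zeta\neq1$, so $\zeta\mapsto[\alpha^\zeta]$ is a topological embedding of $\bT$ into $\Out(M)$. Let $\zeta,\zeta'$ have infinite order. If $[\alpha^\zeta]$ and $[\alpha^{\zeta'}]$ are conjugate, then $\zeta\mapsto\zeta'$ extends to a continuous automorphism of $\bT$, so $\zeta'=\zeta^{\pm1}$. This gives continuum many conjugacy classes of injective $\Z$-kernels.
\end{remark}

\section{Classifying spaces}\label{sec:classifying}
To pass from liftings to kernels we use a variant of the Duskin nerve of $\cG_M$ in which the cocycle identity is not imposed.

\begin{definition}\label{def:E}
Let $E_k$ be the space of families $\alpha_{ij}\in\Aut(M)$ and $u_{ijl}\in U(M)$, for $0\leq i\leq j\leq l\leq k$, such that $\alpha_{ii}=\id$, $u_{iij}=u_{ijj}=1$ and
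\[
    \alpha_{ij}\alpha_{jl}=\Ad_{u_{ijl}}\alpha_{il}\ .
\]
Monotone maps act on the indices and make $E$ a simplicial space.
\end{definition}

Let $K$ be the simplicial space with $K_k=Z^3(\Delta^k,\bT)$, where $\Delta^k$ is the standard simplicial $k$-simplex. The equation
\begin{equation}\label{eqn:tetra}
    \alpha_{ij}(u_{jlm})\,u_{ijm}=\omega_{ijlm}\,u_{ijl}\,u_{ilm}
\end{equation}
defines a simplicial map $\omega\colon E\to K$. That $\omega$ is a cocycle is the usual computation of \cite[Lemma 7.1]{EM47}. A point of $\Hom(X,E)$ labels the edges of $X$ by automorphisms and the triangles by unitaries, trivially on degenerate simplices, subject to one relation for each triangle. In particular
\[
    \Hom(N\Gamma,E)=\cA(\Gamma)\quad,\quad\Hom(X,K)=Z^3(X,\bT)\ .
\]

Call an inclusion $X\subset X'$ of countable simplicial sets an \emph{expansion} if $X'$ is obtained from $X$ by a well-ordered sequence of pushouts along horn inclusions $\Lambda^k_i\subset\Delta^k$ with $k\geq2$.

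\begin{lemma}\label{lem:expansion}
For an expansion $X\subset X'$ there are a countable set $J$ and a homeomorphism over $Z^3(X',\bT)$
\[
    \Hom(X',E)\cong\big(\Hom(X,E)\times_{Z^3(X,\bT)}Z^3(X',\bT)\big)\times U(M)^J\ .
\]
\end{lemma}
\begin{proof}
Let $J$ be the set of triangles that fill horns of dimension $2$. The map records the restriction to $X$, the anomaly on $X'$, and the unitaries on the triangles in $J$. We show that these data can be prescribed freely and determine all labels continuously, one horn at a time.

Filling a horn of dimension $2$ adds an edge and a triangle. The unitary on the triangle is arbitrary, and it determines the automorphism on the new edge.

Filling a horn of dimension $3$ adds a triangle and a tetrahedron. Given the value of the anomaly on the tetrahedron, equation \eqref{eqn:tetra} has a unique solution for the missing unitary. This unitary satisfies the relation of its triangle. Indeed, the identity
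\[
    \alpha_{01}\theta_{123}\alpha_{01}^{-1}\theta_{013}=\theta_{012}\theta_{023}
\]
holds both for $\theta_{ijl}=\Ad_{u_{ijl}}$ and for $\theta_{ijl}=\alpha_{ij}\alpha_{jl}\alpha_{il}^{-1}$. These two families agree on three faces, and hence on the fourth.

Filling a horn of dimension at least $4$ adds no edges or triangles, so labellings extend uniquely. A $3$-cocycle has at most one extension over such a filling, so the extended labelling has the prescribed anomaly.
\end{proof}

For $m\geq0$ let $X_m=(N\Gamma\times\Delta^m)/(\ast\times\Delta^m)$. The vertex $0$ of $\Delta^m$ gives an inclusion $N\Gamma=X_0\subset X_m$.

\begin{lemma}\label{lem:levelwise}
The map $\Hom(X,E)\to\Hom(X,K)$ is a homotopy equivalence if $X=\Delta^k$ or $X=X_m$.
\end{lemma}
\begin{proof}
The simplex $\Delta^k$ is an expansion of the union of its edges at the vertex $0$: attach the faces $\{0\}\cup\sigma$ with $0\notin\sigma$ and $\dim\sigma\geq1$ in order of dimension. Lemma \ref{lem:expansion} gives $E_k\cong\Aut(M)^k\times K_k\times U(M)^J$ over $K_k$, and both $\Aut(M)$ and $U(M)$ are contractible.

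For $X_m$ it is enough to show that $X_0\subset X_m$ is an expansion. The claim then follows from Lemma \ref{lem:expansion}, because a pullback of the shrinkable map in Theorem \ref{thm:contraction} is shrinkable. Working over the non-degenerate simplices of $N\Gamma$ in order of dimension, we are reduced to the inclusion
\[
    (\partial\Delta^j\times\Delta^m)\cup(\Delta^j\times\{0\})\ \subset\ \Delta^j\times\Delta^m\ ,\qquad j\geq1\ .
\]
The missing non-degenerate simplices are the chains in $[j]\times[m]$ that project onto $[j]$ and contain a vertex $(a,b)$ with $b>0$. For such a chain let $(a,b)$ be the first vertex of this kind. Pair the chain with the one obtained by inserting or deleting $(a,0)$. Order the pairs by dimension, and then by the number of vertices with positive second coordinate. Every face of the larger member of a pair, except for its partner, lies in the subcomplex or in an earlier pair. So each pair is added by filling a horn, whose dimension is at least $j+1\geq2$.
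\end{proof}

Let $\fb\colon H^3(\Gamma,\bT)\to H^4(\Gamma,\Z)$ be the Bockstein map of $\Z\to\R\to\bT$. Its image is the kernel of $H^4(\Gamma,\Z)\to H^4(\Gamma,\R)$.

\begin{theorem}\label{thm:main}
Let $M=L(\bF_\infty)$. There is a weak equivalence $\cB\Out(M)\simeq K(\Z,4)$ such that the following holds for every countable group $\Gamma$.
\begin{enumerate}[(i)]
\item For a $\Gamma$-kernel $\bar\alpha$, the class of $B\bar\alpha$ in $H^4(\Gamma,\Z)$ is $\fb(\ob(\bar\alpha))$.
\item The map
\[
    B\colon\Hom(\Gamma,\Out(M))\to\Map_*(B\Gamma,\cB\Out(M))
\]
is a weak equivalence onto the union of the path components whose class vanishes in $H^4(\Gamma,\R)$.
\item The same is true for the restriction of $B$ to the injective kernels.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $L_k$ be the space of real $3$-cochains on $\Delta^k$ whose coboundary is integral, and let $K(\Z,4)$ denote the simplicial set $k\mapsto Z^4(\Delta^k,\Z)$. Consider the zig-zag of simplicial spaces
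\begin{equation}\label{eqn:zigzag}
    N\Out(M)\xleftarrow{\ p\ }E\xrightarrow{\ \omega\ }K\xleftarrow{\ \exp\ }L\xrightarrow{\ \delta\ }K(\Z,4)\ .
\end{equation}
Here $p$ takes the classes of the $\alpha_{ij}$, $\exp(r)=e^{2\pi ir}$ and $\delta$ is the coboundary. Each of these simplicial spaces $Y$ has a single vertex. Associate to it the bisimplicial set
\[
    F(Y)_{m,n}=S_n\Hom(X_m,Y)=\Hom(X_m,S_nY)\ .
\]
For fixed $n$ this is the simplicial mapping space $\Map_*(N\Gamma,S_nY)$. An element of $F(Y)_{n,n}$ can be evaluated on $(\sigma,\id_{[n]})$ for $\sigma\in N_n\Gamma$, with value in $S_nY_n$. This gives a map, natural in $Y$,
\[
    \varepsilon_Y\colon|F(Y)|\to\Map_*(B\Gamma,|Y|)\ .
\]
We have $\Hom(X_m,N\Out(M))=\Hom(\Gamma,\Out(M))$ for every $m$, so $\varepsilon_{N\Out(M)}$ is the map $B$. At the other end, $\varepsilon_{K(\Z,4)}$ is the standard weak equivalence between simplicial and topological mapping spaces. We now examine the four arrows.

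\emph{The map $p$.} For each $n$ the map $S_nE\to S_nN\Out(M)$ is a trivial Kan fibration. The lifting property for $\partial\Delta^1\subset\Delta^1$ and for $\partial\Delta^2\subset\Delta^2$ is Lemma \ref{lem:lifting}. In higher dimensions boundaries have unique fillers on both sides. A trivial Kan fibration induces one on mapping spaces. Hence $|p|$ and $|F(p)|$ are weak equivalences.

\emph{The map $\omega$.} Both $|\omega|$ and $|F(\omega)|$ are weak equivalences by Lemma \ref{lem:levelwise}.

\emph{The map $\exp$.} Each $L_k\to K_k$ is a covering homomorphism. Therefore $S_nL\to S_nK$ is a surjection of simplicial abelian groups, with kernel the contractible group $k\mapsto C^3(\Delta^k,\Z)$. It is thus a trivial Kan fibration, and $|\exp|$ and $|F(\exp)|$ are weak equivalences.

\emph{The map $\delta$.} For any $X$ the map $\Hom(X,L)\to Z^4(X,\Z)$ has convex fibres and a totally disconnected target. On singular complexes it is therefore a weak equivalence onto its image, which is the discrete set of integral cocycles that are real coboundaries. For $X=\Delta^k$ this is the set of all cocycles, so $|\delta|$ is a weak equivalence. Taking $X=X_m\simeq N\Gamma$, we see that $|F(\delta)|$ is a weak equivalence onto the components of $\Map_*(N\Gamma,K(\Z,4))$ that vanish in $H^4(\Gamma,\R)$.

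The realisation of \eqref{eqn:zigzag} is the required weak equivalence, and (ii) follows from the naturality of $\varepsilon$. To follow a kernel through \eqref{eqn:zigzag} one chooses a lifting, lifts its anomaly to a real cochain, and takes the coboundary. This is the definition of $\fb(\ob(\bar\alpha))$, which proves (i).

For (iii) let $F'\subset F(N\Out(M))$ consist of the singular simplices of injective kernels, and let $F''\subset F(E)$ be its preimage. The map $F''\to F'$ is a trivial Kan fibration for each $n$, being a pullback of one. The section of Proposition \ref{prop:section} and the homotopy of Theorem \ref{thm:contraction} stay within the anomalous actions with injective underlying kernel. So the proof of Lemma \ref{lem:levelwise} also shows that $|F''|\to|F(K)|$ is a weak equivalence, and we conclude as before.
\end{proof}

\begin{corollary}\label{cor:homotopygroups}
Two $\Gamma$-kernels on $M$ are homotopic if and only if their obstructions differ by an element in the image of $H^3(\Gamma,\R)$. At every base point
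\[
    \pi_k\Hom(\Gamma,\Out(M))\cong
    \begin{cases}
        H^{4-k}(\Gamma,\Z) & \text{if } k=1,2,3\ ,\\
        0 & \text{if } k\geq4\ .
    \end{cases}
\]
If $\Gamma$ is finite, then $B$ is a weak equivalence and $\ob$ is a bijection from the set of homotopy classes of kernels onto $H^3(\Gamma,\bT)$.
\end{corollary}
\begin{proof}
Use Theorem \ref{thm:main}, the Bockstein sequence, and the isomorphism $\pi_k\Map_*(B\Gamma,K(\Z,4))\cong\widetilde H^{4-k}(B\Gamma,\Z)$. A finite group has no real cohomology in positive degrees.
\end{proof}

\begin{remark}
The argument given for $p$ applies equally to the map from the Duskin nerve of $P\cG_M$ to $N\Out(M)$. Hence $B^DP\cG_M\simeq\cB\Out(M)$, and the transformation \eqref{eqn:intromap} for $P\cG_M$ is $\fb\circ\ob$. By Theorem \ref{thm:main} two kernels have the same image under it exactly when they are homotopic.
\end{remark}

\section{Actions of unitary tensor categories}\label{sec:categories}
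Let $\cC$ be a strict unitary tensor category with simple unit and countably many simple objects, see \cite{NT13}. Let $I\ni\one$ be a set of representatives of the simple objects, and let $d_X$ be the dimension of $X$. A \emph{word} is a finite sequence in $I\setminus\{\one\}$, regarded as an object of $\cC$ through the tensor product. The empty word is $\one$.

Put $\cM=M\vt B(\ell^2)$, with its trace $\Tr$, and $\fn=\cM\cap L^2(\cM)$. Endomorphisms are unital and normal.

\begin{definition}\label{def:action}
An \emph{outer spherical action} $\rho$ of $\cC$ on $\cM$ consists of endomorphisms $\rho_W$, one for each word, with $\rho_\one=\id$ and $\rho_{WW'}=\rho_W\rho_{W'}$, and of linear bijections
\[
    \cC(W,W')\to\{T\in\cM: T\rho_W(x)=\rho_{W'}(x)T\text{ for all }x\in\cM\}\quad,\quad f\mapsto\rho(f)\ .
\]
These are required to preserve composition and adjoints, and to satisfy for all $Y\in I$
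\[
    \rho(f\otimes1_Y)=\rho(f)\ ,\quad\rho(1_Y\otimes f)=\rho_Y(\rho(f))\ ,\quad\Tr\circ\rho_Y=d_Y\Tr\ .
\]
The set $\Act(\cC)$ of such actions has the weakest topology in which $\rho\mapsto\rho_Y(a)$ is $\|\cdot\|_2$-continuous for all $Y\in I$, $a\in\fn$, and $\rho\mapsto\rho(f)$ is $*$-strongly continuous for all $f$.
\end{definition}

Under the usual correspondence between endomorphisms and bimodules, these are the fully faithful unitary tensor functors from $\cC$ to $M$-bimodules under which each object has equal left and right dimension. Such functors are constructed in \cite{BHP12}, following \cite{PS03}, so $\Act(\cC)$ is not empty. It is metrisable.

If $\rho^n\to\rho$ and $x_n\to x$ boundedly and $*$-strongly, then
\begin{equation}\label{eqn:jointcont}
    \rho^n_Y(x_n)\to\rho_Y(x)\quad\text{$*$-strongly.}
\end{equation}
Indeed, for $a\in\fn$ we have $\rho_Y^n(a)\to\rho_Y(a)$ and $\rho^n_Y(x_na)\to\rho_Y(xa)$ in $\|\cdot\|_2$, and $\rho_Y(\fn)\cM$ spans a dense subspace of $L^2(\cM)$.

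An action can be perturbed by arbitrary unitaries $(v_Y)_{Y\in I\setminus\{\one\}}$. Put $v_\one=1$ and $v_{YW}=v_Y\rho_Y(v_W)$, and replace $\rho_W$ by $\Ad_{v_W}\rho_W$ and $\rho(f)$ by $v_{W'}\rho(f)v_W^*$. By \eqref{eqn:jointcont} the result is jointly continuous in $\rho$ and $v$.

\begin{lemma}\label{lem:trace}
Let $\rho\in\Act(\cC)$, let $X,X',Y,Z\in I$, and let $t\in\cC(Z,YX)$ and $t'\in\cC(Z,YX')$. For $x\in\cM\cap L^1(\cM)$,
\[
    \Tr\big(\rho(t)^*\rho_Y(x)\rho(t')\big)=
    \begin{cases}
        d_Zd_X^{-1}\,(t^*t')\Tr(x) & \text{if } X=X'\ ,\\
        0 & \text{otherwise}\ ,
    \end{cases}
\]
where $t^*t'\in\cC(Z,Z)$ is regarded as a scalar.
\end{lemma}
\begin{proof}
Let $r\in\cC(\one,\bar YY)$ be an isometry and put $\phi(y)=\rho(r)^*\rho_{\bar Y}(y)\rho(r)$. Then $\rho_Y\phi$ is a normal conditional expectation onto $\rho_Y(\cM)$. This subfactor is irreducible, so there is only one such expectation, and it is the trace-preserving one. Hence $\Tr(\rho_Y(x)y)=d_Y\Tr(x\phi(y))$. For $y=\rho(t't^*)$ the element $\phi(y)$ is the image under $\rho$ of the normalised partial trace of $t't^*$, which lies in $\cC(X,X')$. It vanishes if $X\neq X'$. If $X=X'$, it is the normalised categorical trace of $t't^*$, namely $d_Zd_X^{-1}d_Y^{-1}\,t^*t'$.
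\end{proof}

\subsection{The linking algebra}
The Haar unitaries $c_g$ of Section \ref{sec:joining} will be replaced by infinite circular matrices. We first build the algebra in which they live. It does not depend on any action.

Let $S$ be generated by a free family of circular elements $z^X_{ij}$, for $X\in I$ and $i,j\geq1$, with $\|z^X_{ij}\|_2^2=d_X^{-1}$. Inside $M_2(M*M*S)$ place the first copy of $M$ in the upper left corner and the second copy in the lower right corner. Let $N$ be the von Neumann algebra generated by this copy of $M\oplus M$ and the elements $z^X_{ij}e_{12}$. Normalise its trace so that $e_{11}$ has trace one.

Let $z=z^\one_{11}$ and let $z=w_0|z|$ be its polar decomposition. Then $w_0$ is unitary and $w=w_0e_{12}\in N$. Put
\[
    \wM=e_{11}Ne_{11}\ ,\quad j_0(x)=x\oplus0\ ,\quad j_1(y)=w(0\oplus y)w^*\ .
\]
The algebra $\wM$ is generated by $j_0(M)$, $j_1(M)$, $w_0|z|w_0^*$ and the elements $z'w_0^*$, where $z'\neq z$ runs through the other circular generators. The first three of these are free. By (F2) the $z'w_0^*$ form a circular family that is free from them. As $|z|$ has diffuse distribution, $\wM=j_0(M)*j_1(M)*\Phi(K)$ for some $K$, and Lemma \ref{lem:path} applies.

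Now put $\cN=N\vt B(\ell^2)$, $\wcM=\wM\vt B(\ell^2)$ and $\cD=\cM\oplus\cM\subset\cN$. Let $E_\cD\colon\cN\to\cD$ be the trace-preserving expectation. We keep the names $w$, $j_i$ and $\varphi_t$ for the amplifications. For finite matrices $a,b\in\cM$ define
\[
    c_X(a,b)=(a\oplus0)\,\big(z^X_{ij}e_{12}\big)_{i,j}\,(0\oplus b)\in\cN\ .
\]
These elements form a $\cD$-valued circular family in the sense of \cite{Sp98,Sh99}. That is, the expectation of a product of elements of $\cD$, of the $c_X(a,b)$ and of their adjoints is given by the Wick formula: it is the sum, over non-crossing pairings, of nested covariances. The non-zero covariances are
\begin{equation}\label{eqn:cov}
\begin{aligned}
    E_\cD\big(c_X(a,b)\,(0\oplus y)\,c_X(a',b')^*\big)&=d_X^{-1}\Tr(byb'^*)\,(aa'^*\oplus0)\ ,\\
    E_\cD\big(c_X(a,b)^*\,(x\oplus0)\,c_X(a',b')\big)&=d_X^{-1}\Tr(a^*xa')\,(0\oplus b^*b')\ .
\end{aligned}
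\end{equation}
A circular element is the sum of a creation and an annihilation operator on the Fock module, so \eqref{eqn:cov} gives
\begin{equation}\label{eqn:bounds}
    \|c_X(a,b)\|\leq\|a\|\|b\|_2+\|a\|_2\|b\|\quad,\quad\|c_X(a,b)\|_2=d_X^{-1/2}\|a\|_2\|b\|_2\ .
\end{equation}
Approximating $a,b\in\fn$ by their finite corners, we therefore obtain elements $c_X(a,b)\in\cN$ for all $a,b\in\fn$. They are bilinear in $(a,b)$ and satisfy $c_X(xa,by)=(x\oplus0)c_X(a,b)(0\oplus y)$. The approximants are bounded and converge $*$-strongly, so the Wick formula, \eqref{eqn:cov} and \eqref{eqn:bounds} remain valid.

\subsection{The free joining of two actions}
Let $\rho,\sigma\in\Act(\cC)$. For $Z\in I$ and a word $W$ choose an orthonormal basis $O(Z,W)$ of $\cC(Z,W)$ for the inner product $t^*t'$. Define
\[
    c_W(a,b)=\sum_{Z\in I}\ \sum_{t\in O(Z,W)}c_Z\big(a\rho(t),\sigma(t)^*b\big)\ .
\]
The sum is finite, does not depend on the bases, and agrees with the earlier definition for $W\in I$. Expanding $ft$ in the basis $O(Z,W')$ gives
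\begin{equation}\label{eqn:natural}
    c_W(a\rho(f),b)=c_{W'}(a,\sigma(f)b)\qquad\text{for }f\in\cC(W,W')\ .
\end{equation}

\begin{lemma}\label{lem:catjoining}
For each word $V$ there is a unique endomorphism $\theta_V$ of $\cN$ that restricts to $\rho_V\oplus\sigma_V$ on $\cD$ and satisfies
\begin{equation}\label{eqn:theta}
    \theta_V(c_W(a,b))=c_{VW}(\rho_V(a),\sigma_V(b))
\end{equation}
for all words $W$ and $a,b\in\fn$. Moreover:
\begin{enumerate}[(i)]
\item $\theta_{VV'}=\theta_V\theta_{V'}$ and $\Tr\circ\theta_V=d_V\Tr$.
\item For $f\in\cC(V,V')$ the element $\theta(f)=\rho(f)\oplus\sigma(f)$ intertwines $\theta_V$ and $\theta_{V'}$.
\item For $x\in\cN\cap L^2(\cN)$ the map $(\rho,\sigma)\mapsto\theta_V(x)$ is $\|\cdot\|_2$-continuous.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $Y\in I$ and put $\eta=\rho_Y\oplus\sigma_Y$. For $X\in I$ let $C_X(a,b)=c_{YX}(\rho_Y(a),\sigma_Y(b))$. In the following sum $Z\in I$, $t\in O(Z,YX)$ and $t'\in O(Z,YX')$, and we omit the zero summand in $\cD$. By \eqref{eqn:cov} and Lemma \ref{lem:trace} for $\sigma$,
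\begin{align*}
    &E_\cD\big(C_X(a,b)\,(0\oplus\sigma_Y(y))\,C_{X'}(a',b')^*\big)\\
    &\qquad=\sum_{Z,t,t'}d_Z^{-1}\Tr\big(\sigma(t)^*\sigma_Y(byb'^*)\sigma(t')\big)\,\rho_Y(a)\rho(tt'^*)\rho_Y(a')^*\\
    &\qquad=\delta_{X,X'}\,d_X^{-1}\Tr(byb'^*)\,\rho_Y(aa'^*)\ ,
\end{align*}
where we used $\sum_{Z,t}tt^*=1$. The second covariance in \eqref{eqn:cov} is treated in the same way, using Lemma \ref{lem:trace} for $\rho$.

Consider the substitution that applies $\eta$ to $\cD$ and replaces $c_X(a,b)$ by $C_X(a,b)$. We have shown that it changes every covariance by $\eta$. By the Wick formula it changes the expectation of every $*$-polynomial by $\eta$. Since $E_\cD$ is faithful, the substitution is a well-defined $*$-homomorphism $\theta_Y$ on a weakly dense $*$-subalgebra of $\cN$, and $E_\cD\theta_Y=\eta E_\cD$. If $\psi$ is a faithful normal state on $\cD$, then $\theta_Y$ pulls the faithful normal state $\psi E_\cD$ back to the faithful normal state $\psi\eta E_\cD$. Hence $\theta_Y$ extends to a normal endomorphism of $\cN$. The relation $E_\cD\theta_Y=\eta E_\cD$ shows that it multiplies the trace by $d_Y$.

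For a word $W$ we get from \eqref{eqn:natural}
\begin{align*}
    \theta_Y(c_W(a,b))&=\sum_{Z,t}c_{YZ}\big(\rho_Y(a)\rho(1_Y\otimes t),\sigma(1_Y\otimes t)^*\sigma_Y(b)\big)\\
    &=c_{YW}(\rho_Y(a),\sigma_Y(b))\ .
\end{align*}
Defining $\theta_V$ by composition, we obtain \eqref{eqn:theta} and (i). Uniqueness is clear.

(ii) The intertwining relation holds on $\cD$. Applying \eqref{eqn:natural} to $f\otimes1_X$ gives
\begin{align*}
    \theta(f)\,\theta_V(c_X(a,b))&=c_{VX}\big(\rho_{V'}(a)\rho(f),\sigma_V(b)\big)\\
    &=c_{V'X}\big(\rho_{V'}(a),\sigma_{V'}(b)\sigma(f)\big)=\theta_{V'}(c_X(a,b))\,\theta(f)\ .
\end{align*}
The relation on $c_X(a,b)^*$ is the adjoint of this one for $f^*$.

(iii) Let $x$ lie in $\fn\oplus\fn$ or be of the form $c_X(a,b)$. By \eqref{eqn:bounds} the element $\theta_V(x)$ is $\|\cdot\|_2$-continuous in $(\rho,\sigma)$, and it is uniformly bounded in norm. The same is then true on the $*$-algebra these elements generate, which is dense in $L^2(\cN)$. This suffices, since $d_V^{-1/2}\theta_V$ is a $\|\cdot\|_2$-isometry.
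\end{proof}

\begin{theorem}\label{thm:categories}
Let $\cC$ be a unitary tensor category with simple unit and countably many simple objects. The space $\Act(\cC)$ of outer spherical actions of $\cC$ on $L(\bF_\infty)\vt B(\ell^2)$ is contractible.
\end{theorem}
\begin{proof}
Let $\rho,\sigma\in\Act(\cC)$. The endomorphisms $\theta_V$ fix $e_{11}$, so they restrict to endomorphisms $\gamma_V$ of $\wcM$. Put $\gamma(f)=j_0(\rho(f))$. We have $\gamma_Vj_0=j_0\rho_V$. By Lemma \ref{lem:intertwiner} every intertwiner from $\gamma_V$ to $\gamma_{V'}$ lies in $j_0(\cM)$, and is therefore of the form $\gamma(f)$. Together with Lemma \ref{lem:catjoining}, this shows that $\gamma$ is an outer spherical action on $\wcM$.

The elements $v_V=w\,\theta_V(w^*)$ are unitaries in $\wcM$ and satisfy $v_{YW}=v_Y\gamma_Y(v_W)$. By Lemma \ref{lem:catjoining}(iii) and the argument for \eqref{eqn:jointcont}, they depend $*$-strongly continuously on $(\rho,\sigma)$. For $f\in\cC(V,V')$ we have
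\[
    \Ad_{v_V}\gamma_V\,j_1=j_1\sigma_V\quad,\quad v_{V'}\gamma(f)v_V^*=w\,\theta(f)\,w^*=j_1(\sigma(f))\ .
\]
The unitary group of $\wcM$ is contractible in the strong topology, by the argument of Dixmier and Douady \cite{DD63}. Fix a homotopy $\kappa_t$ from the constant map $\kappa_0=1$ to $\kappa_1=\id$, and let $\gamma^t$ be the perturbation of $\gamma$ by $(\kappa_t(v_Y))_Y$. Then $\gamma^t$ is continuous in $(\rho,\sigma,t)$. Moreover $\gamma^0$ extends $\rho$ along $j_0$, and $\gamma^1$ extends $\sigma$ along $j_1$.

Put $h_0(\rho,\sigma)=\rho$ and $h_1(\rho,\sigma)=\sigma$. For $0<t<1$ let $h_t(\rho,\sigma)\in\Act(\cC)$ consist of the endomorphisms $\varphi_t^{-1}\gamma_V^t\varphi_t$ and the operators $\varphi_t^{-1}(\gamma^t(f))$. This is continuous for $0<t<1$. At $t=0$ and $t=1$, continuity of the endomorphisms follows from the second identity in \eqref{eqn:ends}, which holds equally for endomorphisms and $x\in\fn$. Continuity of the operators follows from
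\[
    \|(\varphi_t^{-1}(y)-x)a\|_2=\|y\varphi_t(a)-\varphi_t(xa)\|_2\qquad(x\in\cM,\ y\in\wcM,\ a\in\fn)\ ,
\]
applied to $y=\gamma^t(f)$ and $y=\gamma^t(f^*)$. Thus $h$ is continuous. For any fixed $\sigma$ the homotopy $h_t(\,\cdot\,,\sigma)$ contracts $\Act(\cC)$.
\end{proof}

\subsection{Subfactors}
We recall Longo's description of subfactors \cite{Lo94}. An irreducible finite index subfactor $\cP\subset\cM$ has a canonical endomorphism $\lambda$ of $\cM$, which carries a $Q$-system structure. If $m$ is the isometric comultiplication, intertwining $\lambda$ and $\lambda^2$, then $x\mapsto m^*\lambda(x)m$ is the conditional expectation onto $\cP$. Conversely, every $Q$-system of endomorphisms that contains the identity exactly once arises in this way. The standard invariant of $\cP\subset\cM$ is the tensor category generated by $\lambda$ together with this $Q$-system. An irreducible subfactor is extremal, so each simple object of this category multiplies the trace by its dimension, see \cite{Po94}.

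\begin{corollary}\label{cor:subfactors}
Let $\cP_0$ and $\cP_1$ be irreducible finite index subfactors of $L(\bF_\infty)\vt B(\ell^2)$ with isomorphic standard invariants. Then they belong to a family $(\cP_t)_{t\in[0,1]}$ of subfactors with that standard invariant whose conditional expectations depend pointwise $*$-strongly continuously on $t$.
\end{corollary}
\begin{proof}
Let $(\cC,Q)$ be the common standard invariant. Decompose $Q=X_1\oplus\dots\oplus X_n$ with $X_k\in I$, and let $m^j_{kl}\in\cC(X_j,X_kX_l)$ be the components of the comultiplication. For $i=0,1$ the subfactor $\cP_i$ gives an action $\rho^i\in\Act(\cC)$ and isometries $s^i_1,\dots,s^i_n\in\cM$ with $\sum_ks_k^is_k^{i*}=1$. Its $Q$-system is obtained by inserting these into
\[
    \lambda(x)=\sum_ks_k\rho_{X_k}(x)s_k^*\quad,\quad m=\sum_{j,k,l}s_k\,\rho_{X_k}(s_l)\,\rho(m^j_{kl})\,s_j^*\ .
\]
Join $\rho^0$ to $\rho^1$ by Theorem \ref{thm:categories}. Join $(s_k^0)$ to $(s_k^1)$ by multiplying on the left with a path of unitaries from $1$ to $\sum_ks_k^1s_k^{0*}$. For each $t$ the formulas give the image $(\lambda_t,m_t)$ of $Q$ under a fully faithful unitary tensor functor, and hence a subfactor $\cP_t$ with standard invariant $(\cC,Q)$. The expectations $m_t^*\lambda_t(\,\cdot\,)m_t$ are continuous in $t$ by \eqref{eqn:jointcont}.
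\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:lifting}}\label{appendix}
We start with the contraction of Popa and Takesaki \cite{PT93}. By R\u{a}dulescu \cite{Ra92} there is a continuous flow $\vartheta$ on $M\vt B(\ell^2)$ with $\Tr\circ\vartheta_s=e^{-s}\Tr$. Such a flow is a dual action, so there is a projection $f$ of trace one with $\vartheta_s(f)\leq f$ for $s\geq0$. Identify $M$ with the corner cut out by $f$. The maps
\[
    u\mapsto\vartheta_s(u)+f-\vartheta_s(f)\ ,\qquad0\leq s<\infty\ ,
\]
multiply $\|u-1\|_2$ by $e^{-s/2}$. They therefore contract $U(M)$, and they contract every $\|\cdot\|_2$-ball around $1$ within itself.

The quotient map $U(M)\to PU(M)$ is a principal $\bT$-bundle. Near the identity it has the section that picks the representative with $\tau(u)>0$, which is the representative closest to $1$. As $PU(M)\cong\Inn(M)$, maps from a simplex to $\Inn(M)$ lift to $U(M)$. The section also shows that the images of small balls are contractible. So the identity of $\Inn(M)$ has a basis of contractible neighbourhoods.

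It remains to lift a continuous map $\bar a\colon\Delta\to\Out(M)$ defined on a simplex. We use Michael's selection theorem \cite[Theorem 1.2]{Mi56} in the following form. Let $x\mapsto T_x$ be a lower semicontinuous family of non-empty closed subsets of a completely metrisable space $T$, indexed by a finite-dimensional compact metric space. Suppose that every neighbourhood $O$ of a point of $T$ contains a neighbourhood $O'$ of that point such that, for all $x$, every map from a sphere to $O'\cap T_x$ is null-homotopic in $O\cap T_x$. Then the family has a continuous selection near every point.

Take $T=\Aut(M)$ and let $T_x$ be the coset $\bar a(x)$. The cosets are closed, and the family is lower semicontinuous because $\Aut(M)\to\Out(M)$ is open. Let $O$ be a neighbourhood of $\alpha$. Choose a neighbourhood $W$ of the identity with $\alpha WW\subset O$. Then choose a neighbourhood $V\subset W$ of the identity such that $V^{-1}V\cap\Inn(M)$ contracts inside $W\cap\Inn(M)$. If $\beta\in\alpha V\cap T_x$, then
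\[
    \alpha V\cap T_x\subset\beta\,(V^{-1}V\cap\Inn(M))\ ,
\]
and this set contracts inside $\beta(W\cap\Inn(M))\subset O\cap T_x$. So $O'=\alpha V$ has the required property.

Hence $\bar a$ has continuous local lifts. The pullback of $\Aut(M)\to\Out(M)$ along $\bar a$ is then a locally trivial principal $\Inn(M)$-bundle over a simplex. It is trivial, and a global section is the required lift. \qed

\end{document}
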